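\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\PD}{\mathbf{P}_{\!D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\KK}{\widetilde{\mathsf{K}}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\so}{\mathsf{o}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
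\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Gromov-Witten/Pairs correspondence via double point degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a projective 3-fold $X$ degenerate to a transverse union
$X_1\cup_D X_2$. We show that the Gromov-Witten/Pairs descendent
correspondence for $X$, vanishing cohomology included, follows from the
correspondence for $X_1$, $X_2$, and a $\PP^1$-bundle over $D$. No relative
or equivariant correspondence is needed.

Starting from the toric case, we obtain a short proof of the theorem of
Pandharipande and Pixton on Fano and Calabi-Yau complete intersections in
products of projective spaces. The proof also covers complete intersections
of arbitrary degree and descendents of odd classes.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

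\subsection{Overview}

The Gromov-Witten/Pairs (GW/P) correspondence \cite{MNOP,PT,PPDC} predicts
that the stable map and stable pair invariants of a 3-fold agree after the
substitution $-q=e^{iu}$. Pandharipande and Pixton proved the descendent form
of the correspondence for toric 3-folds in \cite{PPDC}. In \cite{PP}, they
deduced it for even classes on Fano and Calabi-Yau complete intersections in
products of projective spaces. We give a new proof of the second result.

The argument of \cite{PP} follows the degeneration scheme of \cite{MP} and
proves a correspondence for each relative geometry met along the way. It
requires capped localization, rubber calculus, three inductions on descendent
depth, a bi-relative residue theory, and separate treatments of $K3$ surfaces
and of the odd cohomology of curves. We replace all of these by two
observations about a degeneration $X\leadsto X_1\cup_D X_2$.
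\begin{enumerate}
\item[(i)] The relative invariants can be eliminated from the degeneration
formula. In each of the two theories,
\begin{equation}\label{slogan}
\ZZ(X)=\ZZ(X_1)\cdot \ZZ(\PD)^{-1}\cdot \ZZ(X_2)\,,
\end{equation}
where $\PD$ is a $\PP^1$-bundle over $D$. The factors are a row, an inverse
matrix, and a column, all formed from \emph{absolute} descendent series.
\item[(ii)] The same formula computes the descendents of vanishing
cohomology. The series of $X$ are invariant under a group $SL_2$ containing
the local monodromy. The invariant tensors of $SL_2$ are generated in degrees
1 and 2, and the generators extend over the degeneration in an explicit way.
\end{enumerate}
The rest is an induction on the dimension and degree of the complete
intersection.

The proof has three inputs:
\begin{enumerate}
\item[$\bullet$] the toric correspondence of \cite{PPDC}, which is also the
starting point of \cite{PP}, and of which we use only the projective
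non-equivariant case,
\item[$\bullet$] the degeneration formulas \cite{Li,LW}, with marked points
as in \cite{Ob},
\item[$\bullet$] standard results on the cohomology of degenerations
\cite{Cl,D2,D3} and of Hilbert schemes of points \cite{G,LQW}.
\end{enumerate}
No result of \cite{PP} is used.

Both observations have antecedents. Formula \eqref{slogan} is a matrix form
of the double point relation of Levine and Pandharipande \cite{LP}. Scalar
forms, obtained from the same four degenerations as ours, occur in
\cite{LP,Tz}. The exchange of relative conditions for descendents is a basic
tool of \cite{MP,PPDC,PP}, and Okounkov \cite{Ok} explains it as a way to
impose boundary conditions and to glue in Donaldson-Thomas theory. The use of
monodromy and invariant theory to reach vanishing cohomology is due to
Arg\"uz, Bousseau, Pandharipande, and Zvonkine \cite{ABPZ}, who work with the
full monodromy group of a complete intersection and with diagonal insertions.
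Oberdieck \cite{Ob} carried their method to stable pairs. Taking \cite{PP} as
input, he added the odd classes for Fano complete intersections in $\PP^n$.
Our contribution is the $SL_2$ argument together with the 2-point classes of
Section \ref{twopt}, which make \eqref{slogan} valid for all insertions in an
arbitrary double point degeneration. The geometric degenerations of Section
\ref{ci} are those of \cite{MP,PP}.

We know of no other proof of the descendent theorem of \cite{PP}. Pardon
\cite{Pardon} proves the correspondence for primary insertions on all 3-folds
with nef anticanonical class by a transversality method, and leaves
descendents open. Maulik and Ranganathan \cite{MR} prove the primary
logarithmic correspondence for toric pairs and announce an application to
descendents. Anderson and Joyce \cite{AJ} prove rationality of the stable
pairs descendent series for superpositive curve classes.

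\subsection{Descendents}

Let $X$ be a nonsingular projective 3-fold, possibly disconnected.
Cohomology has $\C$-coefficients unless stated otherwise. An
\emph{insertion} $\tau_k(\Gamma)$ consists of a finite set $S$, a vector
$k\in\Z_{\geq0}^S$, and a class $\Gamma\in H^*(X^S)$. Insertions are
multiplied by exterior product, so
$$\tau_k(\gamma_1\times\cdots\times\gamma_r)
=\tau_{k_1}(\gamma_1)\cdots\tau_{k_r}(\gamma_r)\,.$$

Let $\overline{M}'_{g,S}(X,\beta)$ be the moduli space of stable maps with
possibly disconnected domains and no contracted connected components. Let
$P_n(X,\beta)$ be the moduli space of stable pairs, and let $\F_j$ be the
universal sheaf pulled back to $P_n(X,\beta)\times X^S$ via the $j^{th}$ copy
of $X$. The invariants of the two theories are
\begin{align*}
\big\langle\tau_k(\Gamma)\big\rangle^{\mathsf{GW}}_{g,\beta}
&=\int_{[\overline{M}'_{g,S}(X,\beta)]^{vir}}
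\ev^*\Gamma\cdot\prod_{j\in S}\psi_j^{k_j}\,,\\
\big\langle\tau_k(\Gamma)\big\rangle^{\mathsf{P}}_{n,\beta}
&=\int_{[P_n(X,\beta)]^{vir}\times X^S}
\Gamma\cdot\prod_{j\in S}\ch_{2+k_j}(\F_j)\,.
\end{align*}
For $\beta=0$, only the empty curve is counted.

\subsection{Descendent correspondence}

The correspondence is defined by the universal matrix of \cite{PPDC},
$$\KK_{\alpha,\widehat\alpha}\in\Q[i,c_1,c_2,c_3]((u))\,,$$
whose indices are partitions with $|\alpha|\geq|\widehat\alpha|>0$. We set
$c_j=c_j(T_X)$.

Let $\Pi$ be a set partition of $S$. For each block $B\in\Pi$, let $\alpha_B$
be the partition with parts $k_j+1$ for $j\in B$, and choose a partition
$\widehat\alpha_B$. Let $\widehat S$ index all the parts of all the
$\widehat\alpha_B$, and let $\widehat k$ be the vector of these parts, each
lowered by 1. The surjections $S\to\Pi\leftarrow\widehat S$ give diagonal
embeddings
$$X^S\xleftarrow{\ \Delta\ }X^\Pi\xrightarrow{\ \widehat\Delta\ }
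X^{\widehat S}\,.$$
The correspondence rule of \cite{PPDC}, signs for odd classes included, is
\begin{equation}\label{bar}
\overline{\tau_k(\Gamma)}=\sum_{\Pi}\sum_{(\widehat\alpha_B)}
\tau_{\widehat k}\Big(\widehat\Delta_*\Big(\Delta^*\Gamma\cdot
\prod_{B\in\Pi}\pr_B^*\KK_{\alpha_B,\widehat\alpha_B}\Big)\Big)\,.
\end{equation}

We build the rule and the usual prefactors into the partition functions.
With $d_\beta=\int_\beta c_1(T_X)$, let
\begin{align*}
\ZZ_{\mathsf P}(X\,|\,\tau)_\beta
&=(-q)^{-d_\beta/2}\sum_n\langle\tau\rangle^{\mathsf P}_{n,\beta}\,q^n\,,\\
\ZZ_{\mathsf{GW}}(X\,|\,\tau)_\beta
&=(-iu)^{d_\beta}\sum_g
\langle\overline\tau\rangle^{\mathsf{GW}}_{g,\beta}\,u^{2g-2}\,.
\end{align*}
A statement about $\ZZ$ without subscript applies to each theory separately.

Let $s=(-q)^{1/2}$. The field $\C(s)$ embeds in $\C((s))$ by Laurent
expansion and in $\C((u))$ by $s=e^{iu/2}$. Two series \emph{match} if they
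are the images of one element of $\C(s)$. We call $X$ \emph{correspondent} if
$\ZZ_{\mathsf P}(X\,|\,\tau)_\beta$ and $\ZZ_{\mathsf{GW}}(X\,|\,\tau)_\beta$
match for all insertions $\tau$ and all $\beta\in H_2(X,\Q)$. Here the series
of a rational class is the sum over its integral lifts. The property is
deformation invariant. The non-equivariant limit of \cite[Theorem 7]{PPDC} is
the following statement.

\vspace{10pt}
\noindent{\bf Toric correspondence.} \emph{Every nonsingular projective toric
3-fold is correspondent.}
\vspace{10pt}

We will need no further information about the entries of $\KK$.

\subsection{Complete intersections}

\begin{Theorem}\label{main}
Let $X\subset\PP^{n_1}\times\cdots\times\PP^{n_m}$ be a nonsingular complete
intersection of dimension 3. For all $\gamma_j\in H^*(X,\Q)$ and
$\beta\in H_2(X,\Z)$,
$$\sum_n\big\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_r}(\gamma_r)
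\big\rangle^{\mathsf P}_{n,\beta}\,q^n\ \in\ \Q(q)\,,$$
and, after the substitution $-q=e^{iu}$,
$$\ZZ_{\mathsf P}\big(X\,\big|\,\tau_{k_1}(\gamma_1)\cdots
\tau_{k_r}(\gamma_r)\big)_\beta
=\ZZ_{\mathsf{GW}}\big(X\,\big|\,\tau_{k_1}(\gamma_1)\cdots
\tau_{k_r}(\gamma_r)\big)_\beta\,.$$
\end{Theorem}

Theorem 1 of \cite{PP} is the case where $X$ is Fano or Calabi-Yau and the
$\gamma_j$ are even. We do not assume that the divisors cutting out $X$ are
ample.

\subsection{Double point degenerations}

A \emph{double point degeneration} $X\leadsto X_1\cup_D X_2$ is a flat
projective morphism from a nonsingular 4-fold to a nonsingular connected
algebraic curve with a point $0$ such that:
\begin{enumerate}
\item[$\bullet$] the morphism is smooth away from $0$, and $X$ is a fiber
over a point near $0$,
\item[$\bullet$] the fiber $X_0$ over $0$ is a reduced union of nonsingular
3-folds $X_1$ and $X_2$ meeting transversely along a surface $D$.
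\end{enumerate}
All of $X$, $X_1$, $X_2$, and $D$ may be disconnected. If $N$ is the normal
bundle of $D$ in $X_1$, then $N^{-1}$ is the normal bundle in $X_2$. Let
$$\pi:\PD=\PP(N\oplus\cO_D)\to D\,.$$

\begin{Theorem}\label{glue}
If $X_1$, $X_2$, and $\PD$ are correspondent, then $X$ is correspondent.
\end{Theorem}

\subsection{Plan of the paper}

The degeneration formula is recalled in Section \ref{rel}. Vanishing
cohomology is treated in Section \ref{van}. In Section \ref{pfglue}, we make
\eqref{slogan} precise and prove Theorem \ref{glue}. Theorem \ref{main} is
deduced in Section \ref{ci}. Curve classes are rational until Section
\ref{tors}.

\section{Relative theories}\label{rel}

\subsection{Definitions}\label{defs}

Let $Y\leadsto Y_1\cup_D Y_2$ be a double point degeneration with total space
$\cY$ and special fiber $Y_0$. We use the spaces of marked points on
expansions, see \cite[Section 2]{Ob}. The space $(Y_j/D)^S$ parameterizes
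$S$-labelled points on an expansion of $Y_j$ along $D$. The points may
coincide, but avoid the singular locus and the relative divisor. The
analogous space $\cY^{[S]}$ for the expanded fibers of $\cY$ is nonsingular
and proper over the base curve. Its general fiber is $Y^S$, and its special
fiber is the reduced normal crossings divisor
$$\cY^{[S]}_0=\bigcup_{I\subset S}C_I\,,\qquad
C_I=(Y_1/D)^I\times(Y_2/D)^{S\setminus I}\,.$$
Forgetting points maps $C_I\subset\cY^{[S]}$ to
$C_{I\cap S'}\subset\cY^{[S']}$ factor by factor. Over a disk about $0$, the
space $\cY^{[S]}$ retracts to its special fiber. Hence a class in
$H^*(\cY^{[S]}_0)$ restricts to $Y^S$.

In each theory there is a space of boundary conditions of size $d$,
$$\cF^{\mathsf P}_d=H^*(\Hilb(D,d))\,,\qquad
\cF^{\mathsf{GW}}_d=\bigoplus_{\lambda\vdash d}
H^*(D^{\ell(\lambda)})^{\Aut(\lambda)}\,.$$
By G\"ottsche's formula \cite{G},
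\begin{equation}\label{gott}
\dim\cF^{\mathsf P}_d=\dim\cF^{\mathsf{GW}}_d\,.
\end{equation}
We never identify the two spaces. Fix a homogeneous basis $\{\mu\}$ of each,
and write $|\mu|=d$.

For $\Gamma\in H^*((Y_j/D)^S)$ and $|\mu|=\beta\cdot D$, the relative series
$$\ZZ\big(Y_j/D\,\big|\,\tau_k(\Gamma)\,\big|\,\mu\big)_\beta$$
is defined as in the absolute case, with the pull-back of $\mu$ added to the
integrand. For pairs, $P_n(X,\beta)\times X^S$ is replaced by the space of
relative stable pairs with marked points on the expanded target
\cite[Section 3]{Ob}. Its virtual class is the flat pull-back of the unmarked
one. For maps, rule \eqref{bar} is applied with the diagonals of the spaces
$(Y_j/D)^S$. The tangent bundle is replaced by $T_{Y_j}(-\log D)$ both in
$\KK$ and in $d_\beta$. The series is 0 if $|\mu|\neq\beta\cdot D$. To fix
signs, we write $\mu$ on the side on which it multiplies the integrand.

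\subsection{Degeneration}

\noindent{\bf Degeneration formula.} \emph{Let $\Gamma\in H^*(\cY_0^{[S]})$
and $b\in H_2(Y_0,\Q)$. Then
\begin{multline}\label{deg}
\sum_{\beta\mapsto b}\ZZ\big(Y\,\big|\,\tau_k(\Gamma)\big)_\beta=\\
\sum_{I\subset S}\ \sum_{\beta_1+\beta_2=b}\ \sum_\mu
\ZZ\big(Y_1/D\,\big|\,\tau_{k_I}(\Gamma'_I)\,\big|\,\mu\big)_{\beta_1}\,
\ZZ\big(Y_2/D\,\big|\,\mu^\vee\,\big|\,
\tau_{k_{S\setminus I}}(\Gamma''_I)\big)_{\beta_2}\,,
\end{multline}
where a sum over the K\"unneth decomposition
$\Gamma|_{C_I}=\sum\Gamma'_I\times\Gamma''_I$ is understood.}
\vspace{10pt}

Here $\{\mu^\vee\}$ is the dual basis multiplied by the standard gluing
factors. These are nonzero monomials in $q$ or $u$ which depend only on
$\mu$.

For pairs, \eqref{deg} is the formula of Li and Wu \cite{LW} pulled back to
the marked moduli spaces \cite[Proposition 3.11]{Ob}. For maps without the
rule \eqref{bar}, it is the formula of Li \cite{Li}, see also \cite{AF}. Both
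are identities of virtual cycles, so $\Gamma$ may be odd and need only be
defined near the special fiber. When $D$ is disconnected, we insert each
bubble along all of $D$ and scale it by a single $\C^*$. The expansions are
then pulled back from the same universal family over the same stack as in the
connected case \cite{ACFW}, and the cited proofs apply unchanged.

The compatibility of \eqref{bar} with degeneration is formal, as observed in
\cite{PP,Ob}. We include the argument. Form each term of \eqref{bar} over a
disk, using
$$\cY^{[S]}\xleftarrow{\ \Delta\ }\cY^{[\Pi]}
\xrightarrow{\ \widehat\Delta\ }\cY^{[\widehat S]}$$
and the log tangent bundle of $\cY$ relative to the base. The latter
restricts to $T_Y$ and to $T_{Y_j}(-\log D)$, so $d_\beta$ is additive. On
the general fiber we recover \eqref{bar} for $Y$. Coincident points lie on
the same component of an expansion. Hence
$\widehat\Delta^{-1}(C_{\widehat I})$ is empty unless $\widehat I$ is the
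preimage of a subset $\Pi_1\subset\Pi$, and then equals $C_{\Pi_1}$. The
intersection is transverse since the special fibers are reduced. So
$\widehat\Delta_*$ commutes with restriction to $C_{\widehat I}$. Finally, a
pair $\Pi_1\subset\Pi$ is the same as a subset $I\subset S$ together with set
partitions of $I$ and $S\setminus I$. Applying Li's formula to each term and
summing gives \eqref{deg}.

\subsection{Fiber classes}

The bundle $\PD$ has disjoint sections $D_1$ and $D_2$ with normal bundles
$N$ and $N^{-1}$. Consider a monomial
$$a=\tau_{k_1}(\delta_1)\cdots\tau_{k_r}(\delta_r)$$
with homogeneous $\delta_j\in H^*(D)$. If $D'$ is a copy of $D$ in a 3-fold,
let $a(D')$ be the insertion obtained by pushing the $\delta_j$ forward from
$D'$.

\begin{Lemma}\label{fiber}
For each $d\geq0$, there is a set $\cA_d$ of $\dim\cF_d^{\mathsf P}$
monomials for which the square matrix
$$\sum_{\pi_*\beta=0}
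\ZZ_{\mathsf P}\big(\PD/D_1\,\big|\,a(D_2)\,\big|\,\mu\big)_\beta\,,
\qquad a\in\cA_d,\ \ |\mu|=d\,,$$
is invertible. The same set works with $D_1$ and $D_2$ exchanged.
\end{Lemma}

\begin{proof}
We compute the lowest order term in $q$. Consider a relative stable pair in
one of these classes, with support curve $C$ meeting the relative divisor in
a subscheme $Z$ of length $d$. The expanded target is fibered over $D$ in
chains of rational curves, so $R^1\pi_*\cO_C=0$. The composition
$\cO_D\to\pi_*\cO_C\to\cO_Z$ is surjective, so
$$n\geq\chi(\cO_C)\geq d\,.$$
If $n=d$, the sheaf of the pair is $\cO_C$ and $\pi_*\cO_C=\cO_Z$. Then
$C\subset\pi^{-1}(Z)$. Since $\pi^{-1}(Z)$ has the same class and no embedded
points, equality holds, and stability excludes bubbles. The tangent space is
$\Hom(I_C,\cO_C)=\Hom(I_Z,\cO_Z)$. The moduli space for $n=d$ is therefore
$\Hilb(D,d)$, nonsingular of the virtual dimension $2d$.

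Let $\mathcal Z\subset\Hilb(D,d)\times D$ be the universal subscheme. On
$\Hilb(D,d)$, the descendent of a class $\delta$ pushed forward from $D_2$ is
$$\pr_{1*}\big(\ch_{2+k}(\cO_{\mathcal Z})\cdot\pr_2^*\delta\big)\,.$$
For connected $D$, these classes generate the ring $H^*(\Hilb(D,d))$ by
\cite[Theorem 1.2]{LQW}. The disconnected case follows by the K\"unneth
formula, since the classes with $k=0$ and $\delta\in H^0(D)$ separate the
components of $\Hilb(D,d)$. Choose monomials $\cA_d$ which give a basis. The
lowest order term of the matrix is then a matrix of the Poincar\'e pairing.
\end{proof}

\section{Vanishing cohomology}\label{van}

\subsection{Overview}

Fix a double point degeneration $X\leadsto X_1\cup_D X_2$. We have two left
halves, $X_1/D$ and $\PD/D_1$, and two right halves, $X_2/D$ and $\PD/D_2$.
Each of the four ways of joining them is the special fiber of a double point
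degeneration:
\begin{equation}\label{four}
\begin{aligned}
X&\leadsto X_1\cup X_2\,, &\qquad X_1&\leadsto X_1\cup\PD\,,\\
X_2&\leadsto \PD\cup X_2\,, &\qquad \PD&\leadsto\PD\cup\PD\,.
\end{aligned}
\end{equation}
The last three are the degenerations to the normal cones of $D\subset X_1$,
$D\subset X_2$, and $D_1\subset\PD$.

We seek insertions which are defined on all four degenerations and which
determine the theories of $X$. Each special fiber in \eqref{four} maps to
$X_0$ by contracting the copies of $\PD$ to $D$. So every
$\gamma\in H^*(X_0)$ gives such an insertion. The others will involve two
points.

\subsection{Residues}

Let $H=H^*(X)$, and let $T$ be the monodromy about $0$. Let $p:\Sigma\to D$
be the circle bundle of $N$. As a manifold, $X$ is obtained by removing
tubular neighborhoods of $D$ from $X_1$ and $X_2$ and gluing along the common
boundary $\iota:\Sigma\hookrightarrow X$. The monodromy is the Dehn twist
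along the fibers of $p$ in a collar of $\Sigma$, see \cite{Cl}. In terms of
the residue map
$$\mathrm{res}=p_*\iota^*:H^j(X)\to H^{j-1}(D)\,,$$
we have the Picard-Lefschetz formula
\begin{equation}\label{PL}
T-1=\pm\,\iota_*\,p^*\,\mathrm{res}\,,
\end{equation}
with a sign depending only on the degree. Since $\iota^*\iota_*=0$, we have
$(T-1)^2=0$. Let $\sV\subset H^*(D)$ be the image of $\mathrm{res}$.

\begin{Lemma}\label{res}
The following properties hold:
\begin{enumerate}
\item[(i)] $H^T$ is the image of $H^*(X_0)$, and $H/H^T\cong\sV$.
\item[(ii)] The intersection form of $D$ is nondegenerate on $\sV$.
\item[(iii)] $\sV$ is killed by push-forward to $X_1$, by push-forward to
$X_2$, and by multiplication by $c_1(N)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first claim of (i) is the local invariant cycle theorem \cite{Cl}. A
class from $X_0$ restricts on $\Sigma$ to a pull-back via $p$, so
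$H^T\subset\ker(\mathrm{res})$. Formula \eqref{PL} gives the opposite
inclusion.

By \eqref{PL}, for homogeneous $x,y\in H$,
$$\int_X(Tx-x)\cdot y=\pm\int_D\mathrm{res}(x)\cdot\mathrm{res}(y)\,.$$
If $\mathrm{res}(x)$ is orthogonal to $\sV$, then $x\in H^T$ and so
$\mathrm{res}(x)=0$. This proves (ii).

The map $\mathrm{res}$ factors, up to sign, through the first arrow of the
Gysin sequence $H^*(X_j\setminus D)\to H^{*-1}(D)\to H^{*+1}(X_j)$. Hence the
push-forwards vanish on $\sV$. Push-forward to $X_1$ followed by restriction
to $D$ is multiplication by $c_1(N)$.
\end{proof}

\subsection{Two-point classes}\label{twopt}

Let $Y'/D$ be one of the four halves. The space $(Y'/D)^2$ is the blow-up of
$Y'\times Y'$ along $D\times D$. Its boundary consists of the exceptional
divisor $e:E\hookrightarrow(Y'/D)^2$, which is a $\PP^1$-bundle over
$D\times D$, and the strict transforms of $Y'\times D$ and $D\times Y'$. For
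$\kappa\in\sV\otimes\sV\subset H^*(D\times D)$, define a class on $(Y'/D)^2$
by
\begin{equation}\label{kappa}
\kappa_{Y'}=\begin{cases}
e_*\kappa & \text{if } Y'=X_1\text{ or }X_2\,,\\
\big([E]-\pr_1^*[D']-\pr_2^*[D']\big)\cdot\kappa & \text{if } Y'=\PD\,.
\end{cases}
\end{equation}
Here $D'$ is the section of $\PD$ which is not the relative divisor, and
pull-backs from $D\times D$ are omitted from the notation.

\begin{Lemma}\label{extend}
For each degeneration $Y\leadsto Y_1\cup_D Y_2$ in \eqref{four}, there is a
class $\widetilde\kappa\in H^*(\cY_0^{[2]})$ with restrictions
$$\kappa_{Y_1}\text{ on }(Y_1/D)^2\,,\qquad
\kappa_{Y_2}\text{ on }(Y_2/D)^2\,,\qquad
0\text{ on }Y_1\times Y_2\text{ and }Y_2\times Y_1\,.$$
\end{Lemma}

\begin{proof}
Classes on the components of a proper simple normal crossings variety come
from a global class if they agree on the pairwise intersections
\cite[Proposition 8.2.5]{D3}. The components $(Y_1/D)^2$ and $(Y_2/D)^2$ meet
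each other along $E$, and meet the mixed components along the strict
transforms.

The restriction of $\kappa_{Y_j}$ to $E$ is $\xi\cdot\kappa$, where $\xi$ is
the first Chern class of the normal bundle of $E$ in $(Y_j/D)^2$. The
relative canonical class $\omega$ of $E\to D\times D$ differs from $2\xi$ by
pull-backs of $\pm c_1(N)$ from the two factors. By Lemma \ref{res}(iii), the
restriction equals $\frac12\omega\cdot\kappa$ for both values of $j$.

The strict transform of $Y_j\times D$ is isomorphic to $Y_j\times D$ and
meets $E$ transversely in $D\times D$. If $Y_j=X_j$, the restriction of
$\kappa_{Y_j}$ is the push-forward of $\kappa$ to $X_j\times D$. If
$Y_j=\PD$, the restriction is
$$\pr_1^*\big([D]-[D']\big)\cdot\kappa=\pm\pr_1^*c_1(N)\cdot\kappa\,.$$
Both vanish by Lemma \ref{res}(iii). The case of $D\times Y_j$ is symmetric.
\end{proof}

We fix the extensions $\widetilde\kappa$, linearly in $\kappa$ and compatibly
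with degrees. The same symbol denotes the restriction to the general fiber
$Y\times Y$.

\begin{Lemma}\label{span}
The space $(H\otimes H)^T$ is spanned by $H^T\otimes H^T$ and the classes
$\widetilde\kappa$.
\end{Lemma}

\begin{proof}
The classes $\widetilde\kappa$ are $T$-invariant since they extend over the
special fiber. An integral over $X\times X$ of such classes is the sum of the
integrals over the four components $C_I$. Hence, for
$\gamma,\gamma'\in H^*(X_0)$,
$$\int_{X\times X}\widetilde\kappa\cdot\widetilde{\kappa'}
=-2\int_{D\times D}\kappa\cdot\kappa'\,,\qquad
\int_{X\times X}(\gamma\times\gamma')\cdot\widetilde{\kappa'}=0\,.$$
The first equality holds because $\xi$ has degree $-1$ on the fibers of $E$.
The second holds because the integrand on $E$ is pulled back from
$D\times D$. By parts (i) and (ii) of Lemma \ref{res}, $\widetilde\kappa$
lies in $H^T\otimes H^T$ only if $\kappa=0$.

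Suppose $T$ has $h$ Jordan blocks of size 1 and $v$ of size 2. Then
$\dim H^T=h+v$ and $\dim\sV=v$, so our classes span a space of dimension
$(h+v)^2+v^2$. This equals $h^2+2hv+2v^2$, the number of Jordan blocks of $T$
on $H\otimes H$.
\end{proof}

\subsection{Monodromy}

An insertion is \emph{basic} if it has one of the forms
$$\tau_k(\gamma),\ \ \gamma\in H^*(X_0)\,,\qquad\qquad
\tau_{(k,l)}(\widetilde\kappa),\ \ \kappa\in\sV\otimes\sV\,,$$
with $\gamma$ or $\kappa$ homogeneous. A class $\beta\in H_2(X,\Q)$ is
\emph{active} if some series $\ZZ(X\,|\,\tau)_\beta$ is nonzero in at least
one of the two theories.

\begin{Proposition}\label{reduce}
Distinct active classes have distinct images in $H_2(X_0,\Q)$. If the series
of $X$ match for all products of basic insertions, then $X$ is correspondent.
\end{Proposition}

\begin{proof}
Let $G\subset GL(H)$ be the identity component of the Zariski closure of the
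monodromy group of the family over the whole punctured base curve. By
Deligne's semisimplicity theorem \cite[Th\'eor\`eme 4.2.6]{D2}, $G$ is
reductive. It contains the unipotent element $T$. By the Jacobson-Morozov
theorem, there is a homomorphism
$$SL_2\to G\,,\qquad
\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\mapsto T\,,$$
which is trivial if $T=1$. Since $(T-1)^2=0$, each $H^j(X)$ is a sum of
trivial and standard representations of $SL_2$.

Let $\beta$ be active. By deformation invariance, the monodromy orbit of
$\beta$ consists of active classes. These are effective and of fixed degree,
so the orbit is finite. A subgroup of finite index in the monodromy group
therefore fixes $\beta$ and, again by deformation invariance, the linear
functions
$$H^{\otimes S}\ni\Gamma\ \mapsto\ \ZZ\big(X\,|\,\tau_k(\Gamma)\big)_\beta\,.$$
So $\beta$ and these functions are fixed by $G$, and hence by $SL_2$.

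An $SL_2$-invariant linear function is determined by its values on invariant
vectors. Thus $\beta$ is determined by its values on $H^2(X)^{SL_2}$. This
space lies in the image of $H^2(X_0)$, which proves the first claim.

Likewise, matching need only be checked for
$\Gamma\in(H^{\otimes S})^{SL_2}$. By the first fundamental theorem of
invariant theory, the $SL_2$-invariants in a tensor power of $\C^2$ are
spanned by products of copies of the invariant 2-tensor. Hence
$(H^{\otimes S})^{SL_2}$ is spanned by products of elements of $H^T$ and
$(H\otimes H)^T$ placed in disjoint positions. The second claim follows from
Lemmas \ref{res}(i) and \ref{span}.
\end{proof}

\section{Proof of Theorem \ref{glue}}\label{pfglue}

\subsection{Conventions}

Fix basic insertions $\so_1,\ldots,\so_m$. Let $\epsilon_1,\ldots,\epsilon_m$
be supercommuting variables with $\epsilon_j^2=0$, where $\epsilon_j$ has the
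parity of $\so_j$. Consider the even insertion
$$\Omega=\prod_{j=1}^m(1+\epsilon_j\,\so_j)\,.$$
It is defined on each degeneration in \eqref{four}, and so on each general
fiber. It is also defined on each of the four halves, via the map to $X_0$
and the classes \eqref{kappa}. On the spaces of marked points, products are
formed by pull-back along the forgetful maps.

By Lemma \ref{extend}, a product of basic insertions vanishes on $C_I$ if $I$
separates the two points of some $\widetilde\kappa$. Otherwise, it restricts
to the exterior product of the corresponding insertions on the two halves. In
formula \eqref{deg}, each $\so_j$ therefore goes entirely to the left or
entirely to the right. Since $\epsilon_j^2=0$, the sum over $I$ amounts to
inserting $\Omega$ on both sides.

Curve classes of all the 3-folds in \eqref{four} push forward to
$H_2(X_0,\Q)$. Let $Q^\beta$ be the monomial recording the image of $\beta$.
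We work with formal series in the $\epsilon_j$ and the $Q^b$, where $b$ is an
effective class of $X_0$.

\subsection{Matrices}

Let $\cA$ be the disjoint union of the sets $\cA_d$ of Lemma \ref{fiber}, and
write $|a|=d$ for $a\in\cA_d$. In each theory, the four halves define a row
$\sv$, a column $\sw$, and matrices $\sL$ and $\sR$:
\begin{align*}
\sv_\mu&=\sum_\beta Q^\beta\,
\ZZ\big(X_1/D\,\big|\,\Omega\,\big|\,\mu\big)_\beta\,,\\
\sw_\mu&=\sum_\beta Q^\beta\,
\ZZ\big(X_2/D\,\big|\,\mu^\vee\,\big|\,\Omega\big)_\beta\,,\\
\sL_{a\mu}&=\sum_{\beta\cdot D_2=|a|}Q^\beta\,
\ZZ\big(\PD/D_1\,\big|\,a(D_2)\,\Omega\,\big|\,\mu\big)_\beta\,,\\
\sR_{\mu a}&=\sum_{\beta\cdot D_1=|a|}Q^\beta\,
\ZZ\big(\PD/D_2\,\big|\,\mu^\vee\,\big|\,\Omega\,a(D_1)\big)_\beta\,.
\end{align*}

Fix $b$. Since $X_0$ is projective, only finitely many effective classes of
$X_1$, $X_2$, and $D$ map to $b$. The divisors $D_1$ and $D_2$ are
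$\pi$-ample, so the coefficient of $Q^b$ in each entry is a finite sum.
Moreover, $\beta\cdot D_1-\beta\cdot D_2=\int_{\pi_*\beta}c_1(N)$ is bounded.
Hence the coefficient of $Q^b$ in each of $\sv,\sw,\sL,\sR$ has finitely many
nonzero entries in every row and column. Products of such arrays are defined
and associative.

In the last three degenerations of \eqref{four}, the non-relative section of
each copy of $\PD$ extends to a divisor $D\times\C$ in the total space,
disjoint from the other half. The insertion $a$ and the condition on $\beta$
extend with it. Formula \eqref{deg} for the four degenerations therefore
reads
\begin{align}
\sv\sw&=\sum_\beta Q^\beta\,\ZZ\big(X\,\big|\,\Omega\big)_\beta\,,
\label{vw}\\
(\sv\sR)_a&=\sum_{\beta\cdot D=|a|}Q^\beta\,
\ZZ\big(X_1\,\big|\,\Omega\,a(D)\big)_\beta\,,\nonumber\\
(\sL\sw)_a&=\sum_{\beta\cdot D=|a|}Q^\beta\,
\ZZ\big(X_2\,\big|\,a(D)\,\Omega\big)_\beta\,,\nonumber\\
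(\sL\sR)_{aa'}&=\sum_{\substack{\beta\cdot D_2=|a|\\ \beta\cdot D_1=|a'|}}
Q^\beta\,\ZZ\big(\PD\,\big|\,a(D_2)\,\Omega\,a'(D_1)\big)_\beta\,.\nonumber
\end{align}
The right sides are absolute series, with the same insertions in the two
theories. By the hypothesis of Theorem \ref{glue}, the arrays $\sv\sR$,
$\sL\sw$, and $\sL\sR$ of the two theories match coefficient by coefficient.

\subsection{Invertibility}

\begin{Lemma}\label{inv}
In both theories, $\sL$ and $\sR$ are invertible. The matrices
$(\sL\sR)^{-1}$ of the two theories match.
\end{Lemma}

\begin{proof}
Let $\sL_0$ and $\sR_0$ be the constant terms in $Q$ and $\epsilon$. Only
classes with $\pi_*\beta=0$ contribute. So $\sL_0$ and $\sR_0$ are block
diagonal, with one finite block for each $d$. By \eqref{gott}, the blocks are
square in both theories.

For pairs, the blocks are invertible by Lemma \ref{fiber}. The blocks of
$\sL_0\sR_0$ are defined over $\C(s)$ and are the same in both theories.
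Hence they are invertible in Gromov-Witten theory, and so are their square
factors.

The inverses of $\sL$, $\sR$, and $\sL\sR$ are now given by geometric series.
These converge because the $\epsilon_j$ are nilpotent and each $b$ has
finitely many decompositions into nonzero effective classes. The inverses
again have finite rows and columns in each coefficient. For $\sL\sR$, the
entire computation takes place over $\C(s)$.
\end{proof}

\subsection{The gluing formula}

By Lemma \ref{inv}, in each theory we have
$$\sv\sw=(\sv\sR)\,(\sL\sR)^{-1}\,(\sL\sw)\,,$$
which is the precise form of \eqref{slogan}. The three factors on the right
match, so the series $\sv\sw$ match. By \eqref{vw}, the coefficient of
$\epsilon_1\cdots\epsilon_mQ^b$ is
$$\pm\sum_{\beta\mapsto b}\ZZ\big(X\,\big|\,\so_1\cdots\so_m\big)_\beta\,,$$
with the same sign in both theories. By Proposition \ref{reduce}, at most one
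class in the sum is active. Hence the series of $X$ match in every class
$\beta$ for every product of basic insertions. By Proposition \ref{reduce}
again, $X$ is correspondent. \qed

\section{Proof of Theorem \ref{main}}\label{ci}

\subsection{Toric fibrations}

Let $A=\PP^{n_1}\times\cdots\times\PP^{n_m}$. A \emph{toric fibration} is a
smooth toric morphism $M\to A$ from a nonsingular projective toric variety.
Line bundles $\cL$ and $\cL'$ on $A$ give three new toric fibrations:
$$M(\cL)=\PP_M(\cL\oplus\cO)\,,\qquad
M(\cL,\cL')=M(\cL)\times_M M(\cL')\,,$$
and the blow-up $\widetilde M(\cL,\cL')$ of $M(\cL,\cL')$ along one of its
four torus invariant sections over $M$. For $W\subset A$, let $M_W$ be the
preimage of $W$ in $M$.

\begin{Proposition}\label{ind}
Let $M\to A$ be a toric fibration, and let $W\subset A$ be a nonsingular
complete intersection with $\dim M_W=3$. Then $M_W$ is correspondent.
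\end{Proposition}

\subsection{Proof of Proposition \ref{ind}}

We argue for all $M$ at once, by induction on $\dim W$ and then on the sum of
the total degrees of the equations. We may assume $W$ is nonempty. Nonsingular
complete intersections of fixed multidegrees form a connected family, so we
may deform the equations. If all have total degree 1, we take them to be
coordinates. Then $M_W$ is toric, and the toric correspondence applies.

Otherwise, one equation $f$ is a section of $\cL=\cL_1\otimes\cL_2$ with both
$\cL_j$ nontrivial and globally generated. Choose all the equations, and
sections $g_j$ of $\cL_j$, to be general. Let $W_j$ be obtained from $W$ by
replacing $f$ by $g_j$, and let
$$W'=W_1\cap W_2\,,\qquad W''=W'\cap\{f=0\}\,,\qquad C=M_{W''}\,.$$
By Bertini's theorem, all the intersections are transverse (possibly empty).

Replace $f=0$ by $g_1g_2=tf$ in the equations of $M_W$. Near $t=0$, the total
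space is singular only along the curve $C$, where $g_1,g_2,f,t$ vanish. Blow
up the divisor $g_2=t=0$. The two charts are
$$g_2=tx,\ \ f=g_1x\qquad\text{and}\qquad t=g_2y,\ \ g_1=fy\,.$$
After discarding the singular fibers over $t\neq0$, we obtain a double point
degeneration
\begin{equation}\label{d1}
M_W\ \leadsto\ M_{W_1}\cup\Bl_C M_{W_2}\,,\qquad \PD=M(\cL_2)_{W'}\,.
\end{equation}

Next, suppose $C\subset D\subset Y$, where $D$ is a nonsingular surface in a
nonsingular projective 3-fold. In the degeneration of $Y$ to the normal cone
of $D$, the strict transform of $C\times\C$ meets the special fiber in the
section of $\PD$ disjoint from $Y$. Blowing it up gives a double point
degeneration $\Bl_CY\leadsto Y\cup_D\Bl_C\PD$. We apply the construction
first to $M_{W'}\subset M_{W_2}$, with normal bundle $\cL_1$, and then to
$M(\cL_1)_{W''}\subset M(\cL_1)_{W'}$, with normal bundle $\cL$:
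\begin{align}
\Bl_CM_{W_2}\ &\leadsto\ M_{W_2}\cup\Bl_CM(\cL_1)_{W'}\,,
&\PD&=M(\cL_1)_{W'}\,,\label{d2}\\
\Bl_CM(\cL_1)_{W'}\ &\leadsto\
M(\cL_1)_{W'}\cup\widetilde M(\cL_1,\cL)_{W''}\,,
&\PD&=M(\cL_1,\cL)_{W''}\,.\label{d3}
\end{align}

By induction, the restrictions of toric fibrations to $W_1$, $W_2$, $W'$, and
$W''$ which occur here are correspondent. Theorem \ref{glue}, applied in turn
to \eqref{d3}, \eqref{d2}, and \eqref{d1}, shows that $M_W$ is
correspondent. \qed

\subsection{Integral curve classes}\label{tors}

For $M=A$, Proposition \ref{ind} says that the 3-fold $X$ of Theorem
\ref{main} is correspondent. A series in $\Q((q))$ which lies in $\C(s)$ lies
in $\Q(q)$. Theorem \ref{main} is therefore a consequence of the following
lemma. When $X$ is cut out by ample divisors, the lemma is immediate from the
Lefschetz hyperplane theorem.

\begin{Lemma}
If $X$ is a nonsingular complete intersection in a product of projective
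spaces, then $H_2(X,\Z)$ is torsion free.
\end{Lemma}

\begin{proof}
After deformation, every subset of the equations $f_1,\ldots,f_r$ is
transverse. For the sake of induction on $r$, we also allow nonsingular
connected projective curves as factors of the ambient space $A$. Each $f_j$
is a section of an exterior product of globally generated line bundles. On
each factor, such a bundle is ample or trivial.

For nonempty $J\subset\{1,\ldots,r\}$, let $A_J$ be the product of the factors
on which some $f_j$ with $j\in J$ has an ample bundle. These equations cut
out $X_J\subset A_J$ of dimension
$$\rho(J)=\dim A_J-|J|\,.$$
If $\rho(J)\leq1$, replace $A_J$ by each component of $X_J$ in turn and use
induction. So assume $\rho(J)\geq2$ for all $J$.

Let $J_1,\ldots,J_l$ be the maximal sets with $\rho=2$. For $a\neq b$, let $c$
be the total dimension of the factors common to $A_{J_a}$ and $A_{J_b}$. By
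maximality,
$$3\leq\rho(J_a\cup J_b)=4-c+|J_a\cap J_b|\,.$$
A nonempty intersection would give
$c-|J_a\cap J_b|\geq\rho(J_a\cap J_b)\geq2$. So the $J_a$ are disjoint, and
$c\leq1$.

Take coefficients in $\F_p$. Let $U_J\subset A$ be the open set where
$f_j\neq0$ for all $j\in J$. The constant sheaf of $X$ has a resolution by the
constant sheaf of $A$ in degree 0 and the extensions by zero of the constant
sheaves of the $U_J$ in degree $-|J|$. Each $U_J$ is the product of a
nonsingular affine variety of dimension $\dim A_J$ and a projective variety.
Hence $H^j_c(U_J)=0$ for $j<\dim A_J$, and the term $J$ contributes
hypercohomology only in degrees at least $\rho(J)$. The same bound for
$X_{J_a}\subset A_{J_a}$ gives
\begin{equation}\label{lef}
H^j(A_{J_a},X_{J_a})=0\quad\text{for }j\leq2\,.
\end{equation}

Let $\mathcal K$ be the subcomplex formed by the degree 0 term and the terms
with $J$ contained in some $J_a$. All other terms have $\rho\geq3$, so
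$H^2(\mathcal K)\to H^2(X)$ is surjective. By disjointness, \eqref{lef}, and
the K\"unneth formula, there is an exact sequence
$$H^2(A)\to H^2(\mathcal K)\to\bigoplus_aH^3(A_{J_a},X_{J_a})\to H^3(A)\,.$$
Since $c\leq1$, the subspaces $H^3(A_{J_a})\subset H^3(A)$ are independent.
So each component of an element of the kernel of the last map comes from
$H^2(X_{J_a})$. Therefore $H^2(X,\F_p)$ is spanned by pull-backs from $A$ and
from the surfaces $X_{J_a}$.

By \eqref{lef}, the dimension of $H^1(X_{J_a},\F_p)$ does not depend on $p$.
These surfaces thus have torsion free cohomology, as does $A$. Consequently
$H^2(X,\Z)\to H^2(X,\F_p)$ is surjective for all $p$. Hence $H^3(X,\Z)$ is
torsion free, and so is $H_2(X,\Z)$.
\end{proof}

The proof of Theorem \ref{main} is complete. \qed

\end{document}
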